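\documentclass[12pt,a4paper]{amsart}
\usepackage[top=35mm, bottom=35mm, left=30mm, right=30mm]{geometry}
\usepackage{amssymb}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ques}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\F}{\mathbb F}
\newcommand{\m}{\mathfrak m}
\DeclareMathOperator*{\E}{\mathbb E}
\DeclareMathOperator{\Alt}{Alt}

\begin{document}
\title[Roth and Szemer\'edi for amenable groups]{Roth's theorem and the failure of Szemer\'edi's theorem for amenable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

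\begin{abstract}
Multiple recurrence along progressions $x,gx,\dots,g^dx$ is studied for amenable groups. It is shown that the ergodic Roth theorem holds for every finitely generated amenable group: along any F{\o}lner sequence the three-term averages converge, and the limit is positive for sets of positive measure. For four-term progressions both conclusions fail in a finitely generated elementary amenable group. Moreover, the counting form of Szemer\'edi's theorem is shown to be false for finite metabelian groups. Consequences for $\Delta$-weakly mixing sets are given.
\end{abstract}
\keywords{Multiple recurrence, amenable groups, Roth's theorem, Szemer\'edi's theorem, $\Delta$-weakly mixing sets}
\subjclass[2020]{37A30, 37A15, 37B05, 05D10}
\maketitle

\section{Introduction}

This paper determines how much of Szemer\'edi's theorem holds in all finitely generated amenable groups. The answer is exactly the three-term case. We first fix some terminology.

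A sequence $(F_n)$ of non-empty finite subsets of a countable group $G$ is a \emph{F{\o}lner sequence} if $|sF_n\triangle F_n|/|F_n|\to0$ for every $s\in G$. It is \emph{two-sided} if $(F_n^{-1})$ is also a F{\o}lner sequence. The group is \emph{amenable} if it has a F{\o}lner sequence. We write $\E_{g\in F}$ for the average over a finite set $F$. For a measure preserving action of $G$ on a standard probability space $(X,\mu)$ and a set $A$ with $\mu(A)>0$, consider
\begin{equation}\label{eq:main}
\E_{g\in F_n}\mu\bigl(A\cap g^{-1}A\cap g^{-2}A\cap\dots\cap g^{-d}A\bigr).
\end{equation}
For $G=\Z$ the lower limit of \eqref{eq:main} is positive. This is Furstenberg's form \cite{F77} of the theorems of Roth \cite{R53} ($d=2$) and Szemer\'edi \cite{S75}. The limit exists by the work of Host and Kra \cite{HK05} and Ziegler \cite{Z07}.

Huang, Li, Ye and Zhou \cite{HLYZ} used the theorems of Szemer\'edi and Furstenberg to prove that a $\Z$-system with positive entropy, or with a non-distal ergodic measure, contains $\Delta$-weakly mixing sets. They named the unclear status of Szemer\'edi's theorem as the obstacle to treating amenable groups. A single return time can always be found inside a cyclic subgroup. So the issue is whether the return times have positive density in $G$, that is, whether \eqref{eq:main} stays away from zero.

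Several neighbouring problems are understood. For nilpotent groups, recurrence and convergence theorems are due to Leibman \cite{L98}, Walsh \cite{W12} and Zorin-Kranich \cite{ZK16}, and Liu \cite{Liu} found $\Delta$-weakly mixing sets in that setting. Bergelson and Leibman \cite{BL04} showed that recurrence and convergence along $(a^n,b^n)$ fail in finitely generated solvable groups of exponential growth. For general amenable groups, Bergelson, McCutcheon and Zhang \cite{BMZ} and Austin \cite{A16} proved multiple recurrence for several \emph{commuting actions}. These theorems do not apply to \eqref{eq:main}, because $g\mapsto g^2$ is not a homomorphism. Recently Bergelson and Rodr\'iguez-Mart\'in \cite{BR26} proved a mean ergodic theorem along squares and studied the positivity of the two-term averages of $\mu(A\cap g^{-2}A)$.

The first part of the paper proves Roth's theorem with no assumption on the structure or growth of a finitely generated amenable group.

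\begin{thmx}\label{thm:A}
Let a finitely generated amenable group $G$ act on $(X,\mu)$ by measure preserving transformations, and let $(F_n)$ be a F{\o}lner sequence.
\begin{enumerate}
\item For all $f_1,f_2\in L^\infty(\mu)$ the averages $\E_{g\in F_n}f_1(gx)f_2(g^2x)$ converge in $L^2(\mu)$. The limit does not depend on $(F_n)$.
\item If $\mu(A)>0$, then
\[\lim_{n\to\infty}\E_{g\in F_n}\mu(A\cap g^{-1}A\cap g^{-2}A)>0.\]
\end{enumerate}
\end{thmx}

Hence every subset of positive upper density in $G$ contains progressions $x,gx,g^2x$ for a syndetic set of $g$ (Corollary~\ref{cor:comb}). The proof shows that the averages are governed by the factors on which $G$ acts through a virtually $2$-step nilpotent group (Proposition~\ref{prop:char}).

We start from the double Cauchy--Schwarz argument used for finite quasirandom groups by Tao \cite{T13}, Peluse \cite{P18} and Bhangale, Harsha and Roy \cite{BHR}, which brings in conjugacy classes. Character theory is not available here, and F{\o}lner averages cannot be interchanged. We replace these tools by the spectral theorem for limits of averages over conjugates.

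In the second part we show that neither conclusion extends to four terms. By a \emph{$G$-system} we mean an action of $G$ by homeomorphisms of a compact metric space.

\begin{thmx}\label{thm:B}
There exist a finitely generated amenable group $G$, two-sided F{\o}lner sequences $(F_n^-)$ and $(F_n^+)$, a minimal $G$-system $X$ with a unique invariant measure $\mu$, which is weakly mixing, and a clopen set $A$ with $\mu(A)=1/2$, such that
\[g^{-3}A=X\setminus A\quad\text{for all }g\in\bigcup_nF_n^-,\qquad
g^{-3}A=A\quad\text{for all }g\in\bigcup_nF_n^+.\]
In particular, for $d=3$ the averages \eqref{eq:main} vanish along one two-sided F{\o}lner sequence and diverge along another.
\end{thmx}

The closest earlier result is \cite[Theorem A.8]{BR26}. There, averages along $n$-th powers, $n\ge3$, are shown to diverge in an increasing union of finite symmetric groups. We also use a tower of finite permutation groups, a device going back to Hall \cite{H59}. The new points are finite generation and the loss of recurrence. Finitely generated amenable groups with related transitivity properties were built by Hyde and Lodha \cite{HL25}.

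Theorem~\ref{thm:B} uses specially chosen F{\o}lner sequences. A different construction gives failure along all of them, and also for the uniform measure on finite groups.

\begin{thmx}\label{thm:C}
Let $p$ be a prime, $d=p^2-p+1$ and $k\in\N\cup\{\infty\}$. There exist a countable metabelian $p$-group $G$, finite when $k$ is finite, a normal subgroup $N$ of index $p^k$, and a colouring of $G$ with $p$ colours, such that no progression
\[x,\ gx,\ \dots,\ g^dx\qquad(x\in G,\ g\in G\setminus N)\]
is monochromatic.
\end{thmx}

In a finite abelian group, a set of density $\delta$ contains a proportion at least $c_d(\delta)>0$ of the progressions of length $d+1$; see \cite[Section 1]{T13}. For $p=2$, Theorem~\ref{thm:C} gives sets of density at least $1/2$ containing a proportion at most $2^{-k}$ of the four-term progressions.

The final section returns to $\Delta$-weakly mixing sets. It also records the case we leave undecided, namely three-term progressions in amenable groups that are not finitely generated.

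\section{Preliminaries}
Throughout this section $G$ is a countable amenable group.

\subsection{F{\o}lner sequences and syndetic sets}
A set $R\subset G$ is \emph{syndetic} if $KR=G$ for some finite set $K$.

\begin{lem}\label{lem:folner}
Let $(F_n)$ be a F{\o}lner sequence.
\begin{enumerate}
\item A syndetic set has positive lower density along $(F_n)$. A set that is not syndetic is disjoint from all members of some F{\o}lner sequence.
\item For any $\gamma_n\in G$ there is a two-sided F{\o}lner sequence $(F_n')$ with $F_n'\subset F_n\gamma_nF_n^{-1}$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) If $KR=G$, the lower density of $R$ is at least $1/|K|$. If $R$ is not syndetic, choose $x_n\notin F_n^{-1}R$ and use $(F_nx_n)$.

(2) Let $q_n$ be the distribution of $a\gamma_nb^{-1}$, where $a,b$ are independent and uniform in $F_n$. For each $s$, the left and right translates of $q_n$ by $s$ differ from $q_n$ by $o(1)$ in $\ell^1$. With $L_\lambda=\{q_n>\lambda\}$, these two distances are $\int_0^\infty|sL_\lambda\triangle L_\lambda|\,d\lambda$ and $\int_0^\infty|L_\lambda s\triangle L_\lambda|\,d\lambda$, while $\int_0^\infty|L_\lambda|\,d\lambda=1$. Sum over $s$ in finite sets that exhaust $G$ slowly enough. A suitable level set then serves as $F_n'$.
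\end{proof}

\subsection{Unitary representations}
Fix a left invariant mean $\m$ on $\ell^\infty(G)$, obtained as a limit of F{\o}lner averages along an ultrafilter. We write $\m_s$ when the variable is $s$. The following facts are standard; see \cite{KL16}.

Let $\sigma$ be a unitary representation and let $P$ be the projection onto its invariant vectors. The averages of $\sigma(s)v$ along a two-sided F{\o}lner sequence converge to $Pv$ in norm. The averages of a matrix coefficient $\langle\sigma(s)v,w\rangle$ converge to $\langle Pv,w\rangle$ along every F{\o}lner sequence, so this number is also its mean.

A vector $w$ is \emph{weakly mixing} if it is orthogonal to all finite-dimensional invariant subspaces. Then $w\otimes\overline w$ is orthogonal to the invariant vectors of $\sigma\otimes\overline\sigma$, and so $\m_s|\langle\sigma(s)v,w\rangle|^2=0$ for all $v$. For a measure preserving action, the closed span of the finite-dimensional invariant subspaces is the $L^2$ space of a $\sigma$-algebra, called the \emph{Kronecker factor}.

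We use van der Corput's lemma in the following form.

\begin{lem}\label{lem:vdc}
Let $(u_g)_{g\in G}$ be a bounded family in a Hilbert space and let $(F_n)$ be a F{\o}lner sequence. Suppose that $r(s)=\lim_n\E_{g\in F_n}\langle u_{sg},u_g\rangle$ exists for every $s$. Then
\[\limsup_{n\to\infty}\Bigl\|\E_{g\in F_n}u_g\Bigr\|^2\le\m(r).\]
\end{lem}
\begin{proof}
We have $r(st^{-1})=\lim_n\E_{g\in F_n}\langle u_{sg},u_{tg}\rangle$. So $r$ is positive definite, say $r(s)=\langle\sigma(s)v,v\rangle$. For every non-empty finite $K\subset G$, the upper limit in question is at most
\[\lim_n\E_{g\in F_n}\Bigl\|\E_{s\in K}u_{sg}\Bigr\|^2=\E_{s,t\in K}r(st^{-1})=\Bigl\|\E_{t\in K}\sigma(t^{-1})v\Bigr\|^2.\]
As $K$ runs through a two-sided F{\o}lner sequence, this tends to $\|Pv\|^2=\m(r)$.
\end{proof}

\subsection{Nilpotent groups}
Pointwise products of homomorphisms into a nilpotent group are polynomial maps in the sense of Leibman \cite{L02}. So the next statement is a special case of Zorin-Kranich's extension \cite{ZK16} of Walsh's theorem \cite{W12}.

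\begin{thm}\label{thm:ZK}
Let a nilpotent group $\Gamma$ act on $(X,\mu)$ by measure preserving transformations. Let $p_1,p_2\colon G\to\Gamma$ be pointwise products of homomorphisms, and let $f_1,f_2\in L^\infty(\mu)$. Then $\E_{g\in F_n}f_1(p_1(g)x)f_2(p_2(g)x)$ converges in $L^2(\mu)$ for every F{\o}lner sequence, and the limit does not depend on the sequence.
\end{thm}

\begin{lem}\label{lem:nil}
Let a finitely generated nilpotent group $\Gamma$ act on $(X,\mu)$ by measure preserving transformations, and let $\mu(B)>0$. Put $\varphi(g)=\mu(B\cap g^{-1}B\cap g^{-2}B)$. Then $\{\varphi>c\}$ is syndetic in $\Gamma$ for some $c>0$.
\end{lem}
\begin{proof}
After passing to a subgroup of finite index, $\Gamma$ is torsion-free. Then each map $g\mapsto g^l$, $l\ge1$, is injective.

Let $\delta=\mu(B)/2$. By Roth's theorem there is $K$ such that any subset of $\{1,\dots,K\}$ with at least $\delta K$ elements contains a three-term progression. For each $g$, the points $x$ with $g^jx\in B$ for at least $\delta K$ values of $j\in\{1,\dots,K\}$ form a set of measure at least $\delta$. Hence $\varphi(g^l)\ge\delta/K^2$ for some $l\in\{1,\dots,K\}$.

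Let $\Gamma_r$ be the ball of radius $r$ in a word metric. It follows that $\Gamma_{Kr}$ has at least $|\Gamma_r|/K$ elements with $\varphi\ge\delta/K^2$. By \cite{B72}, $|\Gamma_r|$ is comparable to a fixed power of $r$. So the averages of $\varphi$ over balls stay away from zero, and some sequence of balls is a F{\o}lner sequence. By Theorem~\ref{thm:ZK}, the averages of $\varphi$ have the same limit $L>0$ along all F{\o}lner sequences. By Lemma~\ref{lem:folner}(1), the set $\{\varphi>L/2\}$ is syndetic.
\end{proof}

\section{Three-term progressions in finitely generated groups}
This section is devoted to Theorem~\ref{thm:A}. Let $G$ be finitely generated and amenable. Let $G_j$ be the intersection of all subgroups of index at most $j$, and put
\[N_j=[G_j,G_j],\qquad M_j=[G_j,N_j].\]
These are decreasing sequences of normal subgroups. Since $G$ is finitely generated, $G_j$ has finite index. So $G_j/M_j$ is a finitely generated nilpotent group of class at most $2$.

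\begin{lem}\label{lem:tits}
Every finite-dimensional unitary representation of a finite index subgroup of $G$ is trivial on $N_j$ for all large $j$.
\end{lem}
\begin{proof}
The image is amenable, so it is virtually solvable by the Tits alternative \cite{T72}. Its closure is a compact Lie group whose identity component is solvable, hence a torus. The preimage of this torus has finite index in $G$, so it contains $G_j$ for large $j$.
\end{proof}

Until the proof of Theorem~\ref{thm:A} we assume that the action on $(X,\mu)$ is \emph{ergodic}. Write $T_gf=f\circ g$, so that $T_gT_h=T_{hg}$, and put
\[A_n(f_1,f)=\E_{g\in F_n}T_gf_1\cdot T_{g^2}f.\]
Call $f\in L^2(\mu)$ \emph{negligible} if $\|A_n(f_1,f)\|_2\to0$ for every bounded $f_1$ and every F{\o}lner sequence. The negligible functions form a closed subspace.

\subsection{Averages over conjugates}
Fix $f_1$ with $|f_1|\le1$, and let $a_s$ denote both the function $T_sf_1\cdot\overline{f_1}$ and the operator of multiplication by it. To show that $A_n(f_1,f)\to0$, it is enough to find, in every F{\o}lner sequence, a subsequence along which this holds. So we may assume that the weak operator limits
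\[\Psi_s=\lim_n\E_{g\in F_n}T_g^{-1}a_sT_sT_g,\qquad
\Phi_s=\lim_n\E_{g\in F_n}T_g^{-1}T_sT_g=\lim_n\E_{g\in F_n}T_{gsg^{-1}}\]
exist for all $s\in G$.

Conjugation by $T_k$ replaces $g$ by $kg$ in these averages. Hence $\Psi_s$ and $\Phi_s$ commute with every $T_k$. Each $\Phi_s$ is also a weak limit of linear combinations of the $T_k$, so the $\Phi_s$ commute with each other. They are contractions, and
\begin{equation}\label{eq:pd}
\Phi_1=I,\qquad\Phi_s^*=\Phi_{s^{-1}},\qquad\sum_{s,t}c_s\overline{c_t}\,\Phi_{st^{-1}}\ge0
\end{equation}
for every finitely supported family of scalars $(c_s)$. Indeed, these relations hold for the operators $T_{gsg^{-1}}$ with $g$ fixed.

Apply Lemma~\ref{lem:vdc} to $u_g=T_gf_1\cdot T_{g^2}f$. The substitutions $z=gx$ and then $y=gz$ give
\begin{equation}\label{eq:r}
r(s)=\lim_n\E_{g\in F_n}\int a_s(z)f(sgsz)\overline{f(gz)}\,d\mu(z)=\langle\Psi_sT_sf,f\rangle.
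\end{equation}
Thus, to prove that $f$ is negligible, it suffices to show that $\m(r)=0$.

\subsection{Weakly mixing functions}
The next proposition is the main step.

\begin{prop}\label{prop:wm}
If $f$ is bounded, real, and weakly mixing for the action of $N_j$ for every $j$, then $f$ is negligible.
\end{prop}
\begin{proof}
We may assume that $|f|\le1$.

\emph{Step 1: a second use of van der Corput's lemma.}
Fix $s$ and put $v_g(z)=f(sgsz)f(gz)$. By \eqref{eq:r}, $|r(s)|\le\limsup_n\|\E_{g\in F_n}v_g\|_2$. Write $D_k\phi=T_k\phi\cdot\phi$. Substituting $y=gz$, we get
\[\langle v_{kg},v_g\rangle=\int(D_kT_sf)(gsg^{-1}y)\,(D_kf)(y)\,d\mu(y).\]
Lemma~\ref{lem:vdc} therefore gives
\begin{equation}\label{eq:beta}
|r(s)|^2\le\beta(s):=\m_k\langle\Phi_sD_kT_sf,\,D_kf\rangle.
\end{equation}
It remains to prove that $\m(\beta)=0$.

\emph{Step 2: absorbing the mean over $k$.}
On bounded maps $V\colon G\to L^2(\mu)$, define a semi-inner product by
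\[\langle V,W\rangle_{\mathcal H}=\m_k\langle V(k),W(k)\rangle.\]
Let $\mathcal H$ be the resulting Hilbert space. The operators $\Phi_s$ act on $\mathcal H$ pointwise. They remain commuting contractions satisfying \eqref{eq:pd}. Define $V_s\in\mathcal H$ by $V_s(k)=D_kT_sf$. Then
\[\beta(s)=\langle V_s,\Phi_s^*V_1\rangle_{\mathcal H}.\]
By ergodicity, applied to $\phi=T_sf\cdot T_tf$,
\begin{equation}\label{eq:gram}
\langle V_s,V_t\rangle_{\mathcal H}=\m_k\langle T_k\phi,\phi\rangle=\langle T_sf,T_tf\rangle^2.
\end{equation}
In particular $\|V_s\|\le1$.

The $\Phi_s$ generate a commutative unital $C^*$-algebra on $\mathcal H$. By \eqref{eq:pd}, evaluating a character of this algebra on the $\Phi_s$ gives a positive definite function $\tau$ on $G$ with $\tau(1)=1$. By the spectral theorem, there is a measure $\nu$ of mass at most $1$ on the space of such functions with
\begin{equation}\label{eq:spectral}
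\Bigl\|\sum_sc_s\Phi_s^*V_1\Bigr\|^2=\int\Bigl|\sum_sc_s\tau(s)\Bigr|^2d\nu(\tau)
\end{equation}
for all finitely supported real families $(c_s)$.

\emph{Step 3: splitting $\beta$.}
Let $Q\subset G$ be finite and non-empty. Replace $\Phi_s^*$ by $\E_{q\in Q}\Phi_{qs}^*$ in the formula for $\beta(s)$. By \eqref{eq:spectral} and the Cauchy--Schwarz inequality, this changes $\m(\beta)$ by at most $\eta(Q)^{1/2}$, where
\[\eta(Q)=\int\m_s\Bigl|\tau(s)-\E_{q\in Q}\tau(qs)\Bigr|^2d\nu(\tau).\]
We have exchanged $\m_s$ with the integral. This is justified by dominated convergence: for each $\tau$ the squared expression is a matrix coefficient in $s$, so its F{\o}lner averages converge.

By left invariance of $\m$, the mean after the replacement equals
\[\m_s\Bigl\langle\E_{q\in Q}V_{q^{-1}s},\,\Phi_s^*V_1\Bigr\rangle_{\mathcal H}.\]
Since $T_{q^{-1}s}=T_sT_{q^{-1}}$, formula \eqref{eq:gram} shows that the first vector has norm
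\[\zeta(Q)=\Bigl\|\E_{q\in Q}T_{q^{-1}}f\otimes T_{q^{-1}}f\Bigr\|_{L^2(\mu\times\mu)}\]
for every $s$. Hence
\begin{equation}\label{eq:split}
\m(\beta)\le\eta(Q)^{1/2}+\zeta(Q).
\end{equation}

\emph{Step 4: choosing $Q$.}
Let $(Q_{j,l})_l$ be a two-sided F{\o}lner sequence in $N_j$. As $f$ is weakly mixing for $N_j$, we have $\lim_l\zeta(Q_{j,l})=0$ for every $j$.

Fix $\tau$ and write $\tau(s)=\langle\sigma(s)v,v\rangle$. Let $\Pi_j$ be the projection onto the $\sigma(N_j)$-invariant vectors. These projections increase to a projection $\Pi$. We have
\[\tau(s)-\E_{q\in Q_{j,l}}\tau(qs)=\Bigl\langle\sigma(s)v,\ v-\E_{q\in Q_{j,l}}\sigma(q^{-1})v\Bigr\rangle.\]
When $l\to\infty$ and then $j\to\infty$, the second vector tends in norm to $v-\Pi v$. By Lemma~\ref{lem:tits}, the range of $\Pi$ contains every finite-dimensional $G$-invariant subspace. So $v-\Pi v$ is weakly mixing for $G$, and $\m_s|\langle\sigma(s)v,v-\Pi v\rangle|^2=0$. Dominated convergence gives $\lim_j\lim_l\eta(Q_{j,l})=0$. Now \eqref{eq:split} gives $\m(\beta)=0$.
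\end{proof}

\subsection{Almost periodic functions}
For a finite-dimensional irreducible unitary representation $\rho$ of $N_j$, let $H_\rho\subset L^2(\mu)$ be the closed span of all copies of $\rho$ in the representation $q\mapsto T_{q^{-1}}$ of $N_j$.

\begin{lem}\label{lem:ap}
Either every function in $H_\rho$ is negligible, or $H_\rho$ consists of $M_i$-invariant functions for some $i$.
\end{lem}
\begin{proof}
Let $S$ be the subgroup of those $s\in G$ for which $q\mapsto\rho(sqs^{-1})$ is equivalent to $\rho$. It contains $N_j$.

Suppose that $S$ has infinite index, so that $\m(1_S)=0$. Let $f\in H_\rho$ and $s\notin S$. Then $T_sf\in H_{\rho'}$ for some $\rho'$ inequivalent to $\rho$. The operator $\Psi_s$ commutes with the action, so it preserves $H_{\rho'}$, which is orthogonal to $H_\rho$. By \eqref{eq:r}, $r(s)=0$. Thus $\m(r)=0$, and $f$ is negligible.

Suppose now that $S$ has finite index. For $s\in S$ choose a unitary $W_s$ with
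\[\rho(sqs^{-1})=W_s\rho(q)W_s^{-1}\qquad(q\in N_j).\]
By Schur's lemma $W_s$ is unique up to a scalar. So conjugation by $W_s$ defines a unitary representation of $S$ on a matrix algebra. By Lemma~\ref{lem:tits} it is trivial on $N_i$ for some $i\ge j$ with $G_i\subset S$. For $q\in N_i$ we may take $W_q=\rho(q)$, so $\rho(q)$ is a scalar. Then $\rho(sqs^{-1})=\rho(q)$ for $s\in G_i$ and $q\in N_i$. This means that $\rho$ is trivial on $M_i$.
\end{proof}

\subsection{The characteristic factor}
Let $\mathcal N_i$ be the $\sigma$-algebra of $M_i$-invariant sets. These $\sigma$-algebras are $G$-invariant and increase with $i$. Put $\mathcal N=\bigvee_i\mathcal N_i$, and let $P_i$ and $P$ be the conditional expectations onto $\mathcal N_i$ and $\mathcal N$.

\begin{prop}\label{prop:char}
For all $f_1,f_2\in L^\infty(\mu)$,
\[\lim_{i\to\infty}\limsup_{n\to\infty}\|A_n(f_1,f_2)-A_n(P_if_1,P_if_2)\|_2=0.\]
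Consequently $\|A_n(f_1,f_2)-A_n(Pf_1,Pf_2)\|_2\to0$.
\end{prop}
\begin{proof}
The Kronecker factors of the groups $N_j$ increase with $j$. Let $\mathcal K$ be their join. Then $L^2(\mathcal K)$ is the closed span of all the spaces $H_\rho$. Its orthogonal complement is the closed span of the functions $f-\mathbb E(f\mid\mathcal K)$ with $f$ bounded and real. These are negligible by Proposition~\ref{prop:wm}.

The projection $P$ commutes with the action, so it preserves each $H_\rho$ and also $L^2(\mathcal K)^\perp$. If $f$ lies in one of these spaces, then $f-Pf$ is negligible; in the second case of Lemma~\ref{lem:ap} it is zero. Hence $f-Pf$ is negligible for all $f\in L^2(\mu)$, and
\[\limsup_n\|A_n(f_1,f_2)-A_n(f_1,P_if_2)\|_2\le\|f_1\|_\infty\|Pf_2-P_if_2\|_2.\]
The right side tends to $0$ as $i\to\infty$.

For $q\in M_i$ we have $(qg)^2\in M_ig^2$. Substituting $qg$ for $g$ therefore shows that
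\[\|A_n(T_qf_1,P_if_2)-A_n(f_1,P_if_2)\|_2\to0.\]
Since $P_if_1$ is an $L^2$ limit of convex combinations of the $T_qf_1$, we may replace $f_1$ by $P_if_1$. This proves the first claim. The second follows because $P_if\to Pf$ in $L^2(\mu)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
By the ergodic decomposition and dominated convergence, we may assume that the action is ergodic.

(1) By Proposition~\ref{prop:char} we may assume that $f_1$ and $f_2$ are $M_i$-invariant, and so work on the factor $\mathcal N_i$. Split $F_n$ along the cosets $aG_i$. The sets $a^{-1}F_n\cap G_i$ form a F{\o}lner sequence in $G_i$ for large $n$, and their sizes are asymptotic to $|F_n|/[G:G_i]$. For $g=ah$ with $h\in G_i$,
\[f_1(gx)f_2(g^2x)=(T_af_1)(hx)\,(T_{a^2}f_2)\bigl((a^{-1}ha)hx\bigr).\]
Both $h\mapsto h$ and $h\mapsto a^{-1}ha$ induce homomorphisms from $G_i$ to the nilpotent group $G_i/M_i$. Theorem~\ref{thm:ZK} gives convergence on each coset. Interlacing two F{\o}lner sequences shows that they give the same limit.

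(2) Put $f=P1_A$ and $\delta=\mu(A)/2$. By Proposition~\ref{prop:char}, the limit equals
\[\lim_n\E_{g\in F_n}\int f\cdot T_gf\cdot T_{g^2}f\,d\mu.\]
The set $A'=\{f\ge\delta\}$ lies in $\mathcal N$ and has positive measure. So $B=\{P_i1_{A'}>3/4\}$ has positive measure for some $i$. On $B\cap g^{-1}B\cap g^{-2}B$, each of the events $A'$, $g^{-1}A'$, $g^{-2}A'$ has conditional probability greater than $3/4$ given $\mathcal N_i$. Hence
\[\int f\cdot T_gf\cdot T_{g^2}f\,d\mu\ge\frac{\delta^3}{4}\,\mu(B\cap g^{-1}B\cap g^{-2}B).\]
Apply Lemma~\ref{lem:nil} to the action of $G_i/M_i$ on $\mathcal N_i$. The right side exceeds a positive constant on a syndetic subset of $G_i$, which is also syndetic in $G$. Lemma~\ref{lem:folner}(1) completes the proof.
\end{proof}

\begin{cor}\label{cor:comb}
Let $E$ be a subset of a finitely generated amenable group $G$ with positive upper density along some F{\o}lner sequence. Then the set of $g$ for which $E$ contains a progression $x,gx,g^2x$ is syndetic.
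\end{cor}
\begin{proof}
Let $G$ act on $\{0,1\}^G$ by $(g\xi)(h)=\xi(hg)$. Let $X$ be the orbit closure of $1_E$, and put $A=\{\xi\in X:\xi(1)=1\}$. Then $x\in E$ if and only if $x1_E\in A$. A suitable limit of F{\o}lner averages along this orbit is an invariant measure with $\mu(A)>0$. By Theorem~\ref{thm:A} and Lemma~\ref{lem:folner}(1), the open set $A\cap g^{-1}A\cap g^{-2}A$ is non-empty for a syndetic set of $g$. It then contains a point $x1_E$.
\end{proof}

\section{Four-term progressions in finitely generated groups}
This section proves Theorem~\ref{thm:B}. We first build a finitely generated amenable group of signed permutations, and then prescribe the cubes of many of its elements.

\subsection{A tower of finite groups}
For a set $D$, write $-(d,\epsilon)=(d,-\epsilon)$ on $D\times\{\pm1\}$. A map is \emph{odd} if it commutes with negation, and a \emph{signed permutation} is an odd permutation of $D\times\{\pm1\}$. For finite $D$, let $U(D)$ be the group of signed permutations that induce an even permutation of $D$ and change an even number of signs.

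Let $D_0$ have five points, and define inductively
\[\Omega_n=D_n\times\{\pm1\},\quad U_n=U(D_n),\quad
D_{n+1}=D_n\sqcup\{(x,i)_n:x\in U_n,\ 1\le i\le10\}.\]
Embed $U_n$ in $U_{n+1}$ by letting $u$ act as before on $\Omega_n$ and send $(x,i)_n$ to $(ux,i)_n$ without change of sign. Put $D=\bigcup D_n$, $\Omega=\bigcup\Omega_n$ and $U=\bigcup U_n$. Then $U$ is a locally finite group of signed permutations of $\Omega$.

For $n\ge1$, let $\kappa_n\in U_{n+1}$ act on $\Omega_{n+1}$ without changing signs, as the product over $x\in U_{n-1}$ of the disjoint cycles
\[\bigl((x,1)_{n-1}\ (x,2)_{n-1}\ (x,3)_{n-1}\bigr)\quad\text{and}\quad
\bigl((x,4)_{n-1}\ (x,1)_n\ (x,2)_n\ \cdots\ (x,10)_n\bigr).\]
These cycles have lengths $3$ and $11$. The element $\kappa_n$ commutes with $U_{n-1}$ and fixes $\Omega_{n-1}$ pointwise.

\begin{lem}\label{lem:gen}
For $n\ge1$, the groups $U_n$ and $\kappa_nU_n\kappa_n^{-1}$ generate $U_{n+1}$.
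\end{lem}
\begin{proof}
Let $K$ be the group they generate, viewed on $\Omega_{n+1}$. Let $S\subset D_{n+1}$ be the support of $\kappa_n$. We have $|S\cap D_n|=4|U_{n-1}|$ and $|D_n|\ge10|U_{n-1}|+5$. So some $u\in U_n$ moves $S\cap D_n$ off itself. Then $u\notin U_{n-1}$, and hence $uS\cap S=\emptyset$. The element
\[h=\kappa_n\cdot u\kappa_n^{-1}u^{-1}\in K\]
is thus a product of two permutations with disjoint supports. Its eleventh power is supported in $\Omega_n$ and acts non-trivially on $D_n$.

The elements of $K$ supported in $\Omega_n$ restrict to a normal subgroup of $U(D_n)$. This subgroup maps onto the simple group $\Alt(D_n)$. Take the commutator of one of its elements lying over a $3$-cycle $(a\,b\,c)$ with the change of signs at $a$ and at a fourth point. This shows that $K$ contains a change of exactly two signs.

The image of $K$ in $\Alt(D_{n+1})$ contains the alternating groups on $D_n$ and on all sets $vh^iD_n$, where $v\in U_n$ and $1\le i\le10$. The set $vh^iD_n$ contains $(v,i)_n$. It also meets $D_n$, because $h$ fixes a point of $D_n$. The alternating groups on two intersecting sets of size at least three generate the alternating group on their union. So $K$ maps onto $\Alt(D_{n+1})$. By conjugation, $K$ contains every change of two signs. Therefore $K=U_{n+1}$.
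\end{proof}

Put $t_1=1$ and $t_n=\kappa_1\kappa_2\cdots\kappa_{n-1}\in U_n$. For $l\ge n+1$, the permutation $t_l$ agrees with $t_{n+1}$ on $\Omega_n$. So the $t_l$ converge pointwise to an odd injection $t$ of $\Omega$.

To see that $t$ is onto, let $\omega\in\Omega_n$ with $n\ge1$. The point $t_{n+1}^{-1}\omega=\kappa_n^{-1}t_n^{-1}\omega$ lies in $\Omega_n$ or over some $(x,10)_n$. In either case it is fixed by every $\kappa_l$ with $l\ge n+1$. Thus $t$ is a signed permutation, and $t_l^{-1}\to t^{-1}$ pointwise. Define
\[G=\langle U,t\rangle.\]

\begin{prop}\label{prop:group}
The group $G$ has the following properties.
\begin{enumerate}
\item It is finitely generated, and there is a homomorphism $\theta\colon G\to\Z$ with $\theta(t)=1$ and locally finite kernel. In particular $G$ is amenable.
\item For each $r\in\Z$, every odd injection from a finite set $B=-B\subset\Omega$ into $\Omega$ is the restriction of some $\gamma\in G$ with $\theta(\gamma)=r$.
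\item For every finite $E\subset G\setminus\{1\}$, infinitely many points of $D$ are moved by all elements of $E$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) An element $u\in U_n$ commutes with $\kappa_l$ for $l\ge n+1$. Hence
\[tut^{-1}=t_n\kappa_nu\kappa_n^{-1}t_n^{-1}.\]
Since $t_n\in U_n$, Lemma~\ref{lem:gen} shows that $\langle U_n,t\rangle$ contains $U_{n+1}$. So $G=\langle U_1,t\rangle$.

The formula also gives $tUt^{-1}\subset U$. Thus $L=\bigcup_{l\ge0}t^{-l}Ut^l$ is an increasing union. It is a locally finite normal subgroup, and $G/L$ is generated by $t$. If $G/L$ were finite, $L$ would be finitely generated and so finite. This is false, so $G/L\cong\Z$.

(2) Any such injection extends to an element of $U_n$ for large $n$, as the two parities can be corrected on unused points. Apply this to the given map composed with $t^{-r}$ to find $\gamma\in Ut^r$.

(3) Write each $g\in E$ as a word of length at most $\ell$ in $U_1\cup\{t^{\pm1}\}$. Let $g_n\in U_n$ be obtained by replacing $t$ with $t_n$. Since $g_n\to g$ pointwise, $g_n\ne1$ for large $n$. Then $g_n$ has no fixed point in the regular $U_n$-orbit $O_n=\{(x,9)_n:x\in U_n\}$.

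On $O_n$ we have $t=t_n\kappa_n\kappa_{n+1}$. So $t$ agrees with $t_n$ outside $|U_{n-1}|$ points of $O_n$, and the same holds for their inverses. Consequently $g$ agrees with $g_n$ outside $\ell|U_{n-1}|$ points of $O_n$. At least $|U_n|-\ell|E||U_{n-1}|$ points are therefore moved by all of $E$. This number tends to infinity, since $|U_n|\ge(10|U_{n-1}|)!/2$.
\end{proof}

\subsection{Prescribing cubes}
Fix a point $\omega_0\in\Omega$.

\begin{lem}\label{lem:cubes}
For every non-empty finite $F\subset G$, every $\epsilon\in\{\pm1\}$ and every $r\in\Z$, there is $\gamma\in G$ with $\theta(\gamma)=r$ and
\[(a\gamma b^{-1})^3\omega_0=\epsilon\omega_0\qquad\text{for all }a,b\in F.\]
\end{lem}
\begin{proof}
Put $E=F^{-1}F$, $B=\pm F^{-1}\omega_0$ and $C=EB$. The set $E$ is symmetric and contains $1$, so $B\subset C$. Since $a\gamma b^{-1}=b(b^{-1}a\gamma)b^{-1}$, it suffices to arrange that
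\[(e\gamma)^3\alpha=\epsilon\alpha\qquad(e\in E,\ \alpha\in B).\]

Use Proposition~\ref{prop:group}(3) for $E^{-1}E\setminus\{1\}$ repeatedly, each time avoiding finitely many points. This gives odd maps $u\colon B\to\Omega$ and $w\colon C\to\Omega$ such that all the points
\[e\,u(\alpha),\quad e\,w(\beta)\qquad(e\in E,\ \alpha\in B,\ \beta\in C)\]
are distinct and lie outside $C$. Consider the assignments
\[\alpha\mapsto u(\alpha),\qquad e\,u(\alpha)\mapsto e^{-1}w(\epsilon e^{-1}\alpha),\qquad w(\beta)\mapsto\beta.\]
Their sources are distinct. So are their targets, because $(e,\alpha)\mapsto(e^{-1},\epsilon e^{-1}\alpha)$ is injective. They define a finite odd injection, which extends to some $\gamma$ with $\theta(\gamma)=r$. The element $e\gamma$ then acts by
\[\alpha\mapsto e\,u(\alpha)\mapsto w(\epsilon e^{-1}\alpha)\mapsto\epsilon\alpha.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
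Apply Lemma~\ref{lem:cubes} to the members of a F{\o}lner sequence, once for each sign, and then apply Lemma~\ref{lem:folner}(2). We obtain two-sided F{\o}lner sequences $(F_n^\pm)$ with $g^3\omega_0=\pm\omega_0$ for $g\in F_n^\pm$. By taking $r$ large at each stage, we also arrange that
\begin{equation}\label{eq:theta}
\theta(g)\ge n\qquad(g\in F_n^\pm).
\end{equation}

Let $X\cong\{\pm1\}^D$ be the space of odd functions $x\colon\Omega\to\{\pm1\}$, with the action $(gx)(\omega)=x(g^{-1}\omega)$. Let $\mu$ be the uniform product measure, and put $A=\{x:x(\omega_0)=1\}$. For $g\in F_n^\pm$ we have $(g^3x)(\omega_0)=\pm x(\omega_0)$. This gives the two required identities.

By Proposition~\ref{prop:group}(2), $G$ can change the signs of any finitely many coordinates in any prescribed way. So the action is minimal, and $\mu$ is its only invariant measure. The group can also move any finite set of coordinates off itself. Hence the diagonal action on $(X\times X,\mu\times\mu)$ is ergodic, that is, $\mu$ is weakly mixing.

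For $d=3$, the averages \eqref{eq:main} vanish along $(F_n^-)$. Along $(F_n^+)$ they equal the averages for $d=2$, which have a positive limit by Theorem~\ref{thm:A}. So they diverge along the interlaced sequence.
\end{proof}

\section{Progressions in metabelian groups}
In this section we derive Theorem~\ref{thm:C} from a congruence for digit sums.

Let an elementary abelian $p$-group $H$ act on a set $Y$. Let $V$ be the space of finitely supported functions $Y\to\F_p$. An element $g=(b,h)$ of $V\rtimes H$ acts on $V$ by $g\xi=b+h\xi$. For $\xi\in V$, represent its values by integers in $\{0,\dots,p-1\}$, and let $|\xi|\in\Z$ be their sum.

\begin{lem}\label{lem:digit}
For all $g=(b,h)\in V\rtimes H$ and $\xi\in V$,
\[\sum_{i=0}^{p-1}\bigl(|g^{pi+1}\xi|-|g^{pi}\xi|\bigr)\equiv p\sum_{y:\,hy=y}b(y)\pmod{p^2}.\]
\end{lem}
\begin{proof}
The map $g^p$ is translation by $\sigma=b+hb+\dots+h^{p-1}b$. So $g^{pi}\xi=\xi+i\sigma$ and $g^{pi+1}\xi=g\xi+i\sigma$. We compute the contribution of each orbit $O$ of $h$ in $Y$ to the left side. If $|O|=1$, then $\sigma=0$ on $O$. If $|O|=p$, then $\sigma$ has the constant value $\sum_{y\in O}b(y)$ on $O$.

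Suppose that $\sigma\ne0$ on $O$. As $i$ varies, each coordinate in $O$ of $\xi+i\sigma$ runs through $\F_p$, and so does each coordinate in $O$ of $g\xi+i\sigma$. The contribution is zero.

Suppose that $\sigma=0$ on $O$. Then all $p$ terms receive the same contribution from $O$, and it is congruent to $\sum_{y\in O}b(y)$ modulo $p$. The total is $p\sum_{y\in O}b(y)$ modulo $p^2$. This vanishes if $|O|=p$, and equals $p\,b(y)$ if $O=\{y\}$.
\end{proof}

It remains to choose a subgroup of $V\rtimes H$ on which the right side vanishes only for $h=0$.

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Let $H$ be a $k$-dimensional vector space over $\F_p$ with basis $e_1,e_2,\dots$, and write $h_i$ for the coordinates of $h$. For each basis vector put $Y_i=H/\langle e_1,\dots,e_i\rangle$, and let $Y_i'$ be a copy of $H$. The group $H$ acts by translation on $Y=\bigsqcup_i(Y_i\sqcup Y_i')$. Define
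\[G=\Bigl\{(b,h)\in V\rtimes H:\ \sum_{y\in Y_i}b(y)=h_i\ \text{ and }\sum_{y\in Y_i'}b(y)=-h_i\ \text{ for all }i\Bigr\}.\]
Both sides of each defining equation are homomorphisms to $\F_p$, so $G$ is a subgroup. It is metabelian of exponent dividing $p^2$, and finite if $k$ is finite. It maps onto $H$, so $N=G\cap V$ is normal of index $p^k$.

For $(\xi,h)\in G$ the values of $\xi$ sum to zero in $\F_p$, so $p$ divides $|\xi|$. Define the colouring by
\[c(\xi,h)=|\xi|/p\pmod p.\]

Let $g=(b,h)\in G\setminus N$, and let $h_l$ be the last non-zero coordinate of $h$. The fixed points of $h$ in $Y$ are exactly the points of the sets $Y_i$ with $i\ge l$. Therefore
\[\sum_{y:\,hy=y}b(y)=\sum_{i\ge l}h_i=h_l.\]
If $x\in G$ has first component $\xi$, then $g^jx$ has first component $g^j\xi$. By Lemma~\ref{lem:digit},
\[\sum_{i=0}^{p-1}\bigl(c(g^{pi+1}x)-c(g^{pi}x)\bigr)=h_l\ne0.\]
The largest exponent here is $p(p-1)+1=d$. So $c$ is not constant on $x,gx,\dots,g^dx$.
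\end{proof}

\begin{rem}
Let $p=2$. The elements of $N$ have order at most $2$, and by the last identity all other elements have order $4$. So a proportion $1-2^{-k}$ of the four-term progressions have distinct terms, and none of these is monochromatic.

For $k=\infty$, the subgroup $N$ has density zero along every F{\o}lner sequence. Apply the construction in the proof of Corollary~\ref{cor:comb} to a colour class of positive upper density. It gives an action and a set of positive measure for which \eqref{eq:main}, with $d=3$, tends to zero along every F{\o}lner sequence.
\end{rem}

\begin{rem}
For two colours the length four is optimal. Given a finite group $G$ and $f\colon G\to\{\pm1\}$, the proportion of monochromatic three-term progressions is
\[\frac14\Bigl(1+2\bigl(\E_xf(x)\bigr)^2+\E_{x,g}f(x)f(g^2x)\Bigr).\]
For an irreducible representation $\rho$, the operator $\E_g\rho(g^2)$ is the Frobenius--Schur indicator of $\rho$ divided by $\dim\rho$. This scalar is at least $-1/2$. So the proportion is at least $1/8$.
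\end{rem}

\section{\texorpdfstring{$\Delta$}{Delta}-weakly mixing sets}
We now apply the results to the notion of chaos from \cite{HLYZ}, with the times taken from a F{\o}lner sequence.

Let $X$ be a $G$-system, $(F_n)$ a F{\o}lner sequence and $d\ge1$. Call a closed set $E\subset X$ with at least two points \emph{$\Delta$-weakly mixing of order $d$ along $(F_n)$} if the following holds. For every $k$ and all open sets $O_{i,j}$ meeting $E$, where $1\le i\le k$ and $0\le j\le d$, there is $g\in\bigcup_nF_n$ such that
\[E\cap O_{i,0}\cap g^{-1}O_{i,1}\cap\dots\cap g^{-d}O_{i,d}\ne\emptyset\qquad(1\le i\le k).\]

\begin{prop}
Let $G$ be a finitely generated amenable group that is not virtually nilpotent. Let $\mu$ be a mixing invariant measure on a $G$-system, and let $(F_n)$ be any F{\o}lner sequence. Then for all $f_1,f_2\in L^\infty(\mu)$,
\[\E_{g\in F_n}f_1(gx)f_2(g^2x)\longrightarrow\int f_1\,d\mu\int f_2\,d\mu\quad\text{in }L^2(\mu).\]
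If $\mu$ is not a point mass, its support is $\Delta$-weakly mixing of order $2$ along $(F_n)$.
\end{prop}
\begin{proof}
If some $M_i$ were finite, its centralizer in $G_i$ would be a nilpotent subgroup of finite index. So every $M_i$ is infinite, and it acts ergodically because $\mu$ is mixing. Thus $\mathcal N$ is trivial, and the first claim follows from Proposition~\ref{prop:char}. For the second, apply the first to the mixing measure $\mu^k$ and the sets $\prod_iO_{i,j}$, which have positive measure.
\end{proof}

At order three, positive entropy and a weakly mixing measure together do not give even one such set.

\begin{prop}
Let $G$, $X$ and $(F_n^-)$ be as in the proof of Theorem~\ref{thm:B}.
\begin{enumerate}
\item The full shift $\{0,1\}^G$ is $\Delta$-weakly mixing of every order along $(F_n^-)$.
\item The product $X\times\{0,1\}^G$ has positive topological entropy and a weakly mixing invariant measure of full support. It contains no $\Delta$-weakly mixing set of order $3$ along $(F_n^-)$.
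\end{enumerate}
\end{prop}
\begin{proof}
(1) We may assume that the $O_{i,j}$ are cylinders on a finite set $W\subset G$. By \eqref{eq:theta}, the sets $W,Wg,\dots,Wg^d$ are pairwise disjoint for $g\in F_n^-$ and large $n$. The required intersections are then non-empty.

(2) The full shift is a factor, so the entropy is positive. The product of $\mu$ and the uniform Bernoulli measure is weakly mixing and has full support. Any non-empty set meets $A\times\{0,1\}^G$ or its complement. Each of these two open sets $O$ satisfies $O\cap g^{-3}O=\emptyset$ for all $g\in\bigcup_nF_n^-$.
\end{proof}

Finite generation enters the proof of Theorem~\ref{thm:A} through the finite index of $G_j$ and through Lemma~\ref{lem:nil}. Our method does not answer the following question.

\begin{ques}
Does Theorem~\ref{thm:A} hold for every countable amenable group?
\end{ques}

This is already non-trivial for $2$-groups of nilpotency class two. There the squaring map can be $v\mapsto v\otimes v$ on an infinite-dimensional vector space over $\F_2$. This ties the question to the density polynomial Hales--Jewett problem posed in \cite{B96}.

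\end{document}
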